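\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\vL}{\varLambda}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}(2,\RR)}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\exend}{\hfill$\Diamond$}

\begin{document}

\title{Meyer Sets and Positive Lyapunov Exponents at Weak Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
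We first prove that certain $\SL$ cocycles, driven by finitely many codings of circle rotations, have positive Lyapunov exponent however close to the identity their jumps are. We then apply this to a fixed regular model set in $\ZZ$, with finite-dimensional internal group and polyhedral window. For every sufficiently small non-zero coupling, its Schr\"odinger operator has uniformly positive Lyapunov exponent at all energies, and this persists on top of any bounded stationary potential. Finally, for Diophantine frequencies, we deduce that the spectrum has box dimension zero and that wave packets spread at most polylogarithmically in time. Thus a quasicrystal with pure point diffraction can be an insulator at arbitrarily weak coupling.
\end{abstract}

\maketitle

\section{Introduction}

Model sets go back to Meyer \cite{Mey}, and they have become the standard description of quasicrystals \cite{TAO}. As far as diffraction can tell, they are close to lattices. A regular model set has a norm-almost periodic autocorrelation and pure point diffraction \cite{BM}. Strungaru \cite{Str} characterised weighted model combs by almost periodicity, and showed that the visible Bragg peaks of any Meyer set again form a Meyer set.

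Diffraction only accounts for waves which are scattered once. To see whether a wave can travel through a set $\vL\subset\ZZ$, one studies the operator
\begin{equation}\label{eq:H}
 (H\psi)(n)\,=\,\psi(n+1)+\psi(n-1)+V(n)\psi(n)
\end{equation}
on $\ell^2(\ZZ)$ with $V=\lambda 1_{\vL}$, and its Lyapunov exponent $L(E)$, which is the growth rate of the transfer matrices at the energy $E$. For a crystal, $L$ vanishes on the spectrum. For a Bernoulli random set, $L$ is positive at every energy and every coupling $\lambda\neq0$, by Furstenberg's theorem \cite{Fur}. Independent random perturbations have this effect on top of other potentials as well \cite{CDK,Gol,GK}.

The classical quasicrystals side with the crystals. The exponent vanishes on the spectrum for the Fibonacci and all other Sturmian potentials \cite{Sut,BIST}, for codings of circle rotations with rational break points \cite{DL1,DL2}, and for suitable codings of almost all translations of $\TT^2$ \cite{CDFG}. In the Fibonacci case, the dimension of the spectrum tends to $1$ and the transport becomes almost ballistic as $\lambda\to0$ \cite{DG1,DG2}. By Kotani's theorem \cite{Kot}, $L$ is positive almost everywhere in all these examples, but their spectra are null sets. Damanik and Strungaru \cite{DS} describe the resulting picture, in which more order in the diffraction goes with more regular spectral measures, and raise the problem of how little disorder is needed for a structure to behave like a random one.

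Some deterministic potentials are known to have positive exponent at all energies and all couplings. Avila \cite{Avi} constructed limit-periodic ones, whose spectrum can have Hausdorff dimension zero; see also \cite{DGan}. They are built by successive periodic approximation, and need infinitely many generating frequencies. For the skew shift at small coupling we refer to \cite{Kru,Skew}. Among finitely valued potentials, the inductively constructed subshifts of \cite{ADZ} have a spectrum of positive measure, and hence a positive exponent on almost all of it. We are not aware of any earlier model set with polyhedral window whose exponent is known to be positive on the spectrum.

In this paper we show that such model sets exist, and that they need no strength of coupling at all. Fix $m\geq1$ and $\alpha=(\alpha_0,\dots,\alpha_{m+1})\in\RR^{m+2}$. Let $\TT=\RR/\ZZ$. To $x\in\TT^{m+2}$ we attach the \emph{letters}
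\begin{equation}\label{eq:letters}
 s_i(t)\,:=\,1_{[0,1/2)}(x_i+t\alpha_i \bmod 1),\qquad 0\le i\le m+1,\quad t\in\ZZ .
\end{equation}
Put $P=2m+4$, and cut $\ZZ$ into cells of $P$ sites, each made of $m+2$ pairs. In the cell $t$, the pair $i\le m$ is full or empty according to $s_i(t)$. The last pair holds one atom, whose position is given by $s_{m+1}(t)$. That is,
\[
\begin{split}
 \vL_x\,:=\;&\{Pt+2i,\ Pt+2i+1 \mid t\in\ZZ,\ 0\le i\le m,\ s_i(t)=1\}\\
 &\cup\,\{Pt+2m+2+s_{m+1}(t)\mid t\in\ZZ\}.
\end{split}
\]
If $1,\alpha_0,\dots,\alpha_{m+1}$ are rationally independent, this is a regular model set (Proposition~\ref{prop:model}).

Write $\|\cdot\|_{\TT}$ for the distance to $\ZZ$. We say that $a\in\RR$ has \emph{type $\kappa>0$} if $\|2ka\|_{\TT}\ge\kappa/k$ for all $k\ge1$. An irrational number which has no such type is of \emph{unbounded type}, and this is the case for almost every number. We call $\alpha$ \emph{$\kappa$-admissible} if $\alpha_1,\dots,\alpha_{m+1}$ have type $\kappa$ and $\alpha_0$ is of unbounded type.

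We allow a background $V_0$, which is any bounded stationary process independent of $x$. For $V=V_0+\lambda1_{\vL_x}$, let
\[
 L(E)\,:=\,\lim_{n\to\infty}\frac1n\,\EE\log\bigl\|M(V(n-1))\cdots M(V(0))\bigr\|,
 \qquad M(v):=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix},
\]
where the average is over $V_0$ and over Haar measure in $x$. Our main result is the following.

\begin{theorem}\label{thm:A}
For each\/ $0<\kappa\le\frac12$ there are an integer\/ $m_0$ and a finite set\/ $\mathcal N\subset(-2,2)$, containing\/ $0$, with the following property. Let\/ $m\ge m_0$, let\/ $\alpha$ be\/ $\kappa$-admissible and let\/ $\lambda\in(-2,2)\setminus\mathcal N$. Then, for every background\/ $V_0$,
\[
 \inf_{E\in\RR}L(E)\,>\,0 .
\]
The lower bound depends on\/ $V_0$ only through a bound for\/ $\|V_0\|_\infty$.
\end{theorem}

The set $\vL_x$ is fixed before $\lambda$ is chosen, and every small $\lambda\ne0$ is covered. Call $\alpha$ \emph{Diophantine} if $\|k\cdot\alpha\|_{\TT}\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all non-zero $k\in\ZZ^{m+2}$. Admissible Diophantine vectors exist for every $m$ (Example~\ref{ex:dioph}), and for them we get the opposite of the weakly coupled Fibonacci chain.

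\begin{theorem}\label{thm:B}
In the setting of Theorem~$\ref{thm:A}$, let\/ $V_0=0$ and let\/ $\alpha$ be Diophantine. Then there are\/ $C,\vartheta>0$ so that the following statements hold for every\/ $x$.
\begin{itemize}\itemsep=1pt
\item[(i)] For small\/ $\varepsilon$, the spectrum of\/ $H$ is covered by\/ $(\log\frac1\varepsilon)^C$ intervals of length\/ $\varepsilon$. In particular, its box and Hausdorff dimensions are zero.
\item[(ii)] For all\/ $t,N\ge1$, we have\/ $\|1_{\{|n|>N\}}\,\ee^{-\ii tH}e_0\|\le Ct^2\exp(-N^\vartheta)$, where\/ $e_0=1_{\{0\}}$. In particular, each moment of the position grows at most like a power of\/ $\log t$.
\end{itemize}
\end{theorem}

Let us explain where the randomness comes from. Moving $x_i$ by about $1/\ell$ changes about one letter in an interval of length $\ell$. An interval of any length therefore holds about $m$ letters which can be flipped independently. They play the role of the free sites of Bourgain and Kenig \cite{BK}, or of the pivots of Gou\"ezel \cite{Gou}, but their number stays bounded. There is no large parameter, and distant intervals are not independent. So we know no growth at an initial scale, and we cannot rule out long stretches without growth.

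We get around this by following the mean of $\sqrt{\log\|A_n\|}$, where $A_n$ is the transfer matrix. The root is concave, so that a slow stretch next to a fast one gives a gain when the two are merged. A new cancellation can only occur near such a contrast or near an old cancellation, and the flips make it small enough for the gain to pay for it. The size of $\lambda$ enters only through additive errors. This is why $m_0$ does not depend on $\lambda$.

The paper is organised as follows. Section~\ref{sec:geom} collects the geometry we need. In Section~\ref{sec:free} we state a general theorem on cocycles and find the free letters. Section~\ref{sec:mean} contains the main estimate, and Sections~\ref{sec:drift} and~\ref{sec:unb} complete the proof of the general theorem. Theorems~\ref{thm:A} and~\ref{thm:B} are derived in Sections~\ref{sec:model} and~\ref{sec:spec}.

\section{The hyperbolic plane inside a Hilbert space}\label{sec:geom}

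Let $(\HH,d)$ be the upper half plane. The group $\SL$ acts on it by isometries, and $d(\ii,g\ii)=2\log\|g\|$. An elliptic matrix acts as a rotation, and by its \emph{order} we mean the order of this rotation, which may be infinite. The Gromov product is
\[
 (z|w)_o\,:=\,\tfrac12\bigl(d(o,z)+d(o,w)-d(z,w)\bigr).
\]
It satisfies $0\le(z|w)_o\le d(o,z)$ and $(z|w)_o+(z|o)_w=d(o,w)$. We will use three standard facts.
\begin{itemize}\itemsep=2pt
\item[(G1)] There is an absolute $\delta\ge1$ so that $(z|w)_o\ge\min\{(z|u)_o,(u|w)_o\}-\delta$. Moreover, the points at distance $(z|w)_o$ from $o$ on the segments from $o$ to $z$ and from $o$ to $w$ are at most $\delta$ apart \cite[Ch.~III.H.1]{BH}.
\item[(G2)] If these two segments make an angle $\varphi\in(0,\pi]$, then $(z|w)_o\le\log\frac{2}{\sin(\varphi/2)}$. Indeed, $\cosh d(z,w)\ge\sin^2(\varphi/2)\cosh(d(o,z)+d(o,w))$ by the law of cosines.
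\item[(G3)] The metric $d$ is of negative type \cite{FH}. Hence, by Schoenberg's theorem, there are maps $\beta$ and $\phi$ from $\HH$ to real Hilbert spaces with
\[
 \|\beta(z)-\beta(w)\|^2=d(z,w)\quad\text{and}\quad\langle\phi(z),\phi(w)\rangle=\ee^{-d(z,w)} .
\]
\end{itemize}
We call $[z,w]:=\beta(w)-\beta(z)$ a \emph{segment vector}. Then $\langle[o,z],[o,w]\rangle=(z|w)_o$. The formulas $g[z,w]:=[gz,gw]$ and $g\phi(z):=\phi(gz)$ preserve inner products, so they define orthogonal actions of $\SL$ on the closed spans.

For a finite chain of points $(w_i)$ we write, whenever the indices make sense,
\[
 \gamma_i:=(w_{i-1}|w_{i+1})_{w_i}\quad\text{and}\quad \xi_i:=d(w_i,w_{i+1})-\gamma_i-\gamma_{i+1}.
\]
The \emph{core} $\xi_i$ is what remains of the $i$th step after the cancellations with its two neighbours. The first lemma is the usual local-to-global principle, a geometric form of the avalanche principle of \cite{GS}.

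\begin{lemma}\label{lem:chain}
If all cores are at least\/ $4\delta$, then\/ $|(w_a|w_b)_{w_i}-\gamma_i|\le2\delta$ for all\/ $a<i<b$.
\end{lemma}

\begin{proof}
Two applications of (G1) give the implication
\begin{equation}\label{eq:iso}
 (z|u)_o>(u|w)_o+\delta\quad\Longrightarrow\quad|(z|w)_o-(u|w)_o|\le\delta .
\end{equation}
We show by induction on $i>a$ that $|(w_a|w_{i+1})_{w_i}-\gamma_i|\le\delta$. This is trivial for $i=a+1$. If it holds for $i-1$, then
\[
 (w_a|w_{i-1})_{w_i}\,=\,d(w_{i-1},w_i)-(w_a|w_i)_{w_{i-1}}\,\ge\,\gamma_i+3\delta ,
\]
and \eqref{eq:iso} gives the claim for $i$. This settles $b=i+1$. For $b>i+1$, the reversed chain gives $(w_b|w_{i+1})_{w_i}\ge\gamma_i+3\delta$, and we apply \eqref{eq:iso} with $(z,u,w)=(w_b,w_{i+1},w_a)$.
\end{proof}

\begin{lemma}\label{lem:four}
Let\/ $\mu_i$ be the point at distance\/ $\gamma_i$ from\/ $w_i$ on the segment from\/ $w_i$ to\/ $w_{i+1}$. Then
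\begin{itemize}\itemsep=1pt
\item[(i)] $d(\mu_0,\mu_1)\le|\xi_0|+\delta$;
\item[(ii)] $\xi_0\ge-\bigl|\langle[w_{-1},w_0],[w_1,w_2]\rangle\bigr|-\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
By (G1), $\mu_1$ is within $\delta$ of the point at distance $\gamma_1$ from $w_1$ on the segment from $w_1$ to $w_0$. That point has distance $|\xi_0|$ from $\mu_0$, which proves (i). Next, we have $(w_1|w_2)_{w_0}=\xi_0+\gamma_0$ and $(w_{-1}|w_2)_{w_0}=\gamma_0-\langle[w_{-1},w_0],[w_1,w_2]\rangle$. Thus (ii) is (G1) with $o=w_0$ and $u=w_{-1}$.
\end{proof}

We now show that a bounded number of random rotations makes two segments nearly orthogonal, whatever is done between the rotations. The angle of rotation only affects the constant $T$.

\begin{lemma}\label{lem:rot}
Let\/ $Q\ge2$, let\/ $N=Q^3$, and let\/ $R$ be elliptic of order at least\/ $Q$. There is\/ $T=T(R,Q)>0$ so that the quantity
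\[
 \rho(v,v')\,:=\,\frac{|\langle v,v'\rangle|^{1/2}}{\|v\|+\|v'\|+T}\,\in\,[0,1]
\]
has the following property. For all segment vectors\/ $v,v'$, all\/ $g_0,\dots,g_N\in\SL$ and independent fair bits\/ $\sigma_1,\dots,\sigma_N\in\{0,1\}$,
\[
 \EE\,\rho\bigl(v,\;g_NR^{\sigma_N}\cdots g_1R^{\sigma_1}g_0\,v'\bigr)\,\le\,2Q^{-1/8}.
\]
\end{lemma}

\begin{proof}
Let $o$ be the fixed point of $R$, let $\varphi>0$ be the smallest angle between two of the rotations $R^0,\dots,R^{Q-1}$, and put $t=\log\frac2{\sin(\varphi/4)}$. For $u=[z,w]$ we have
\[
 \langle R^iu,R^ju\rangle=(R^iw|R^jw)_o+(R^iz|R^jz)_o-(R^iw|R^jz)_o-(R^iz|R^jw)_o .
\]
Fix $i$, where $0\le i,j<Q$. By (G2), the first two products can exceed $t$ only for $j=i$, and each of the last two for at most one $j$. So $|\langle R^iu,R^ju\rangle|\le2t$ for all but three values of $j$. Hence, in the tensor square,
\begin{equation}\label{eq:avg}
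 \Bigl\|\frac1Q\sum_{j=0}^{Q-1}R^j(u\otimes u)\Bigr\|\,\le\,\sqrt{3/Q}\,\|u\|^2+2t .
\end{equation}

Let $u_i=g_iR^{\sigma_i}\cdots g_1R^{\sigma_1}g_0v'$ and $f_i=\EE(u_i\otimes u_i)$. Since $f_{i+1}=\frac12g_{i+1}(f_i+Rf_i)$, we have
\[
 \|f_{i+1}\|^2=\|f_i\|^2-\tfrac14\|f_i-Rf_i\|^2 .
\]
As $\|f_0\|=\|v'\|^2$, some $i<N$ satisfies $\|f_i-Rf_i\|\le2N^{-1/2}\|v'\|^2$. Averaging \eqref{eq:avg} over $u=u_i$, we get
\[
 \|f_N\|\le\|f_i\|\le\Bigl\|\frac1Q\sum_{j=0}^{Q-1}R^jf_i\Bigr\|+\frac Q2\|f_i-Rf_i\|\le3Q^{-1/2}\|v'\|^2+2t .
\]
With $T^2=tQ^{1/2}$, it follows that
\[
 \EE\langle v,u_N\rangle^2=\langle v\otimes v,f_N\rangle\le3Q^{-1/2}\|v\|^2\bigl(\|v'\|^2+T^2\bigr).
\]
Thus $\EE\rho(v,u_N)^4\le3Q^{-1/2}$, and Jensen's inequality completes the proof.
\end{proof}

\section{Step cocycles and free letters}\label{sec:free}

Let $Y$ be a probability space with an invertible measure preserving map. Let $\Omega$ be the space of pairs $\omega=(y,s)$, where $y\in Y$ and $s=(s_i(t))$ is an array of zeros and ones, and let $S$ be the joint shift. We give $\Omega$ the $S$-invariant law $\PP$ under which $s$ is defined by \eqref{eq:letters}, with $x$ uniform and independent of $y$. For an interval $I$ of integers, $\cF_I$ is the $\sigma$-algebra generated by $y$ and the letters $s_i(t)$ with $t\in I$, and $|I|$ is the cardinality of $I$.

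Let $R\in\SL$ be elliptic, let $h\in\SL$ be hyperbolic, and let $B_0,\dots,B_{m+2}$ be bounded measurable maps from $Y$ to $\SL$. Put
\begin{equation}\label{eq:A}
 A(\omega)\,:=\,B_{m+2}\,h^{s_{m+1}(0)}\,B_{m+1}\,R^{s_m(0)}\,B_m\cdots B_1\,R^{s_0(0)}\,B_0 .
\end{equation}
Let $A_t$, for $t\in\ZZ$, be the cocycle generated by $A$, so that $A_t(\omega)=A(S^{t-1}\omega)\cdots A(\omega)$ for $t>0$. Its exponent is $L_A:=\lim_t\frac1t\EE\log\|A_t\|$. Our goal up to the end of Section~\ref{sec:unb} is the following result.

\begin{theorem}\label{thm:C}
For each\/ $0<\kappa\le\frac12$ there are\/ $m_0$ and\/ $Q$ with the following property. If\/ $m\ge m_0$, if\/ $\alpha$ is\/ $\kappa$-admissible and if\/ $R$ has order at least\/ $Q$, then\/ $L_A\ge c>0$. Here\/ $c$ depends only on\/ $\kappa,\alpha_0,R,h$ and an upper bound for\/ $\|A\|$.
\end{theorem}

From now on, we fix a power of two $K=2^k\ge100/\kappa^2$, and we put $p=\kappa^2/60$. The next lemma says that, with probability at least $p$, one can flip a single letter of a long word, even if a short piece of that word is prescribed.

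\begin{lemma}\label{lem:flip}
Let\/ $\alpha_i$ have type\/ $\kappa$. Let\/ $I',I''$ be disjoint non-empty subintervals of\/ $I$, with
\[
 |I|\le5\ell,\qquad|I'|\le4\ell/K,\qquad|I''|\ge\ell/3
\]
for some\/ $\ell$. Then there are a set\/ $F\subset\TT$ and a measure preserving involution\/ $\iota$ of\/ $F$ so that
\begin{itemize}\itemsep=1pt
\item[(i)] for almost all\/ $x_i\in F$, replacing\/ $x_i$ by\/ $\iota x_i$ changes exactly one letter\/ $s_i(t)$ with\/ $t\in I$, and this\/ $t$ lies in\/ $I''$;
\item[(ii)] given the letters\/ $s_i(t)$ with\/ $t\in I'$, the probability of\/ $x_i\in F$ is at least\/ $p$.
\end{itemize}
\end{lemma}

\begin{proof}
For an interval $J$ of $n$ integers, let $W(J)\subset\TT$ consist of the $2n$ points $-t\alpha_i$ and $\frac12-t\alpha_i$ with $t\in J$. These are the points where a letter in $J$ changes. We claim that all gaps of $W(J)$ lie between $\kappa/(2n)$ and $1/(\kappa n)$.

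The lower bound is immediate from the type. By Dirichlet's theorem, there are coprime $a,q$ with $1\le q\le n$ and $|2q\alpha_i-a|\le1/n$, and then $q\ge\kappa n$. Any $q$ consecutive multiples of $2\alpha_i$ approximate a translate of $\frac1q\ZZ/\ZZ$ to within $1/n$. Their gaps are thus at most $\frac1q+\frac2n\le\frac2{\kappa n}$, and taking preimages under doubling gives the upper bound.

Let $F$ be the union of the open arcs of length $\kappa/(10\ell)$ centred at the points of $W(I'')$. They are disjoint, and each meets $W(I)$ only in its centre. Reflecting each arc in its centre gives $\iota$ and proves (i).

The letters in $I'$ are constant on each arc $U$ of $\TT\setminus W(I')$. The gaps of $W(I'')$ are at most $\eta=3/(\kappa\ell)$, while $U$ has length $|U|\ge\kappa K/(8\ell)\ge3\eta$. So $U$ contains at least $|U|/(2\eta)$ arcs of $F$. These cover a proportion at least $\kappa^2/60$ of $U$, which proves (ii).
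\end{proof}

We will follow the cocycle through a path in $\HH$, and it is important that the base point may depend on nearby letters.

\begin{definition}
A \emph{section of radius $r$} is a bounded measurable map $z\colon\Omega\to\HH$ which depends only on $y$ and on the letters $s_i(t)$ with $|t|\le r$. Its \emph{path} is
\[
 z_t(\omega):=A_t(\omega)^{-1}z(S^t\omega),\qquad t\in\ZZ,
\]
and we write $v(t,t'):=[z_t,z_{t'}]$.
\end{definition}

We have $z_{t+u}(\omega)=A_u(\omega)^{-1}z_t(S^u\omega)$. Therefore, an isometry invariant function of the points $z_t$ with $a\le t\le b$ is $\cF_{[a-r,b+r]}$-measurable, and its law does not change when all times are shifted.

\begin{lemma}\label{lem:orth}
For each\/ $\theta>0$ there are\/ $Q$ and\/ $m_0$, depending only on\/ $\kappa$ and\/ $\theta$, so that the following holds if\/ $m\ge m_0$ and\/ $R$ has order at least\/ $Q$. Let\/ $\ell\ge K$, let\/ $z$ have radius\/ $r\le\ell/K$, and let\/ $t_1<t_2<t_3<t_4$ with\/ $t_3-t_2=\ell$. Let\/ $I$ be an interval with\/ $|I|\le5\ell$ which contains\/ $[t_1-r,t_4+r]$. Then, for every subinterval\/ $I'\neq\varnothing$ of\/ $I$ with\/ $|I'|\le4\ell/K$,
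\[
 \EE\bigl[\rho\bigl(v(t_1,t_2),v(t_3,t_4)\bigr)\bigm|\cF_{I'}\bigr]\,\le\,\theta .
\]
\end{lemma}

\begin{proof}
Choose $Q$ with $2Q^{-1/8}\le\theta/2$, and let $N=Q^3$. The set $(t_2+r,t_3-r)\setminus I'$ contains an interval $I''$ with $|I''|\ge\frac\ell2(1-7/K)\ge\ell/3$. Lemma~\ref{lem:flip} gives sets $F_i$ and involutions $\iota_i$ for $1\le i\le m$. Given $\cF_{I'}$, the events $x_i\in F_i$ are independent, and each has probability at least $p$. If $m_0$ is large enough, fewer than $N$ of them occur with conditional probability at most $\theta/2$. In that case we use $\rho\le1$.

Otherwise, take the first $N$ indices with $x_i\in F_i$. Condition further on the unordered pairs $\{x_i,\iota_ix_i\}$ for these indices, and on all other coordinates. Then the letters in $I$ are fixed, except for $N$ independent fair bits at times in $I''$. Move the path by the isometry $A_{t_2}(\omega)$. Now $z_{t_1}$ and $z_{t_2}$ are fixed points, while $z_{t_3}$ and $z_{t_4}$ are the images of fixed points under $A_\ell(S^{t_2}\omega)^{-1}$. Since $R^{-\sigma}=R^{-1}R^{1-\sigma}$, this matrix is a random product as in Lemma~\ref{lem:rot}. So the conditional mean of $\rho$ is at most $\theta/2$.
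\end{proof}

\section{The mean root of the distance}\label{sec:mean}

The goal of this section is to show that, if $L_A$ is small, then at each large scale some section hardly moves. We measure this by
\[
 \Phi(n)\,:=\,\inf\bigl\{\EE\sqrt{d(z_0,z_n)}\bigm| z\text{ is a section of radius }n/2\bigr\}.
\]

\medskip
\parbox{0.9\textwidth}{\textbf{Note.} \emph{From here to the end of Section~\ref{sec:unb}, we assume that $m\ge m_0$ and that $R$ has order at least $Q$, with $m_0,Q$ from Lemma~\ref{lem:orth}. The number $\theta$ is fixed in Proposition~\ref{prop:Phi}, in terms of $K$ only. We write $C_K$ for constants which depend on $K$ alone, and $C$ for constants which depend only on $\kappa,\theta,R,h$.}}
\medskip

Fix $n\ge1$ and a section $z$ of radius $n/2$. The contrast between two numbers $a,b\ge0$ is measured by
\[
 \psi(a,b)\,:=\,\sqrt{a^2+b^2}-\frac{a+b}{\sqrt2}\,\ge\,0 .
\]
Multiplying by $2\sqrt{a^2+b^2}+\sqrt2(a+b)$, we see that
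\begin{equation}\label{eq:psi}
 (a-b)^2\,\le\,6\max\{a,b\}\,\psi(a,b).
\end{equation}
For $j\ge0$ and $\ell=2^jn$, define
\begin{gather*}
 N_j:=\EE\|v(0,\ell)\|,\qquad G_j:=\EE\sqrt{2(z_{-\ell}|z_\ell)_{z_0}}\,,\\
 D_j:=G_j+\EE\,\psi\bigl(\|v(-\ell,0)\|,\|v(0,\ell)\|\bigr).
\end{gather*}
Since $\|v(-\ell,\ell)\|^2=\|v(-\ell,0)\|^2+\|v(0,\ell)\|^2-2(z_{-\ell}|z_\ell)_{z_0}$, the subadditivity of the root gives
\begin{equation}\label{eq:gain}
 N_{j+1}\,\ge\,\sqrt2\,N_j+D_j-2G_j .
\end{equation}
Here $D_j$ appears as a gain. We show next that the loss $G_j$ can only increase by a small fraction of an earlier gain.

\begin{lemma}\label{lem:loss}
For all\/ $j\ge k$, we have\/ $G_{j+1}\le G_j+C_K\theta D_{j-k}+C$.
\end{lemma}

\begin{proof}
Let $\ell=2^jn$, and consider the chain $w_i=z_{i\ell/K}$ with $|i|\le2K$. Put
\[
 a_i=\|[w_i,w_{i+1}]\|,\qquad\Delta_i=\sqrt{2\gamma_i}+\psi(a_{i-1},a_i),
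\]
and let $a=\max_ia_i$ and $\Delta=\sum_{|i|<2K}\Delta_i$. Each $\Delta_i$ has mean $D_{j-k}$. We have to compare
\[
 \Gamma=(z_{-\ell}|z_\ell)_{z_0}\quad\text{with}\quad\Gamma'=(z_{-2\ell}|z_{2\ell})_{z_0}.
\]

\emph{First case: $a\ge400K^2(\Delta+\delta)$.} By \eqref{eq:psi}, $|a_i-a_{i-1}|\le\sqrt{6a\Delta}\le a/(8K)$, so all $a_i$ are at least $a/2$. As $\gamma_i\le\Delta^2/2$, all cores are at least $a^2/4-\Delta^2\ge4\delta$. Lemma~\ref{lem:chain} gives $\Gamma'\le\Gamma+4\delta$.

\emph{Second case: $a<400K^2(\Delta+\delta)$.} Expanding $\Gamma'=-\langle v(-2\ell,0),v(0,2\ell)\rangle$, we get
\[
 \Gamma'=\Gamma-\langle v(-2\ell,0),v(\ell,2\ell)\rangle-\langle v(-2\ell,-\ell),v(0,\ell)\rangle .
\]
Let $\rho_1,\rho_2$ be the values of $\rho$ on these two pairs of vectors. The roots of the moduli of the two inner products are at most $\rho_1(4Ka+T)$ and $\rho_2(4Ka+T)$.

In both cases, therefore,
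\[
 \sqrt{2\Gamma'}\,\le\,\sqrt{2\Gamma}+C_K(\rho_1+\rho_2)\sum_{|i|<2K}\Delta_i+C .
\]
Let $I=[-2\ell-n/2,\,2\ell+n/2]$. Since $n\le\ell/K$, each $\Delta_i$ is $\cF_{I'}$-measurable for an interval $I'\subset I$ with $|I'|\le4\ell/K$. Lemma~\ref{lem:orth} gives $\EE[(\rho_1+\rho_2)\Delta_i]\le2\theta D_{j-k}$, which completes the proof.
\end{proof}

Together, the two inequalities say that $N_j$ must grow much more slowly than $2^{j/2}$, unless the exponent is positive.

\begin{lemma}\label{lem:slow}
Let\/ $\theta$ be small in terms of\/ $K$, and let\/ $nL_A\le1$. Then, for all\/ $J\ge0$,
\[
 2^{-J/2}N_J\,\le\,C_K\bigl(2^{-J/2}+\theta\bigr)N_0+C .
\]
\end{lemma}

\begin{proof}
Let $\varepsilon=C_K\theta\le\frac1{16}$ be the coefficient from Lemma~\ref{lem:loss}. For $j\le k$ we have $G_j\le\sqrt2N_j\le2KN_0$. Hence, for all $j$,
\[
 G_j\,\le\,2KN_0+Cj+\varepsilon\sum_{i\le j}D_i .
\]
Put $\Sigma_{J'}=\sum_{j<J'}2^{-j/2}D_j$. As $\sum_{j\ge0}2^{-j/2}<4$, we obtain
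\begin{equation}\label{eq:sumG}
 \sum_{J\le j<J'}2^{-j/2}G_j\,\le\,8K2^{-J/2}N_0+C+4\varepsilon\Sigma_{J'} .
\end{equation}
Let $r_j=2^{-j/2}N_j$. Since $z$ is bounded, $d(z_0,z_t)-2\log\|A_t\|$ is bounded. So Jensen's inequality gives $\limsup_jr_j\le\sqrt{2nL_A}\le\sqrt2$. Moreover, \eqref{eq:gain} reads
\begin{equation}\label{eq:tele}
 \sqrt2\,(r_{j+1}-r_j)\,\ge\,2^{-j/2}(D_j-2G_j).
\end{equation}
Summing \eqref{eq:tele} over $0\le j<J'$ and using \eqref{eq:sumG}, we get
\[
 \Sigma_{J'}\,\le\,\sqrt2\,r_{J'}+16KN_0+C+\tfrac12\Sigma_{J'} .
\]
Thus $\Sigma_\infty\le32KN_0+C$. Now sum \eqref{eq:tele} over $j\ge J$ and drop the terms $D_j\ge0$. This gives $r_J\le\sqrt2+\sqrt2\sum_{j\ge J}2^{-j/2}G_j$, and the claim follows from \eqref{eq:sumG}.
\end{proof}

Large cores would add up and contradict Lemma~\ref{lem:slow}. So the cores are small, and Lemma~\ref{lem:four} produces a better section at the next scale.

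\begin{proposition}\label{prop:Phi}
One can choose\/ $\theta$, depending only on\/ $K$, so that
\[
 \Phi(4Kn)\,\le\,\tfrac12\Phi(n)+C\qquad\text{whenever}\quad nL_A\le1 .
\]
\end{proposition}

\begin{proof}
Let $z$ have radius $n/2$, and let $\ell=Kn$. Consider the chain $w_i=z_{i\ell}$, with $v_i=[w_i,w_{i+1}]$. Let $M=2^J\ge4$, and let $\sum'$ run over the pairs $0\le i$, $i+2\le i'<M$. Since $\gamma_i=-\langle v_{i-1},v_i\rangle$, we have
\[
 d(w_0,w_M)=\sum_{i=1}^{M-2}\xi_i+\bigl(\|v_0\|^2-\gamma_1\bigr)+\bigl(\|v_{M-1}\|^2-\gamma_{M-1}\bigr)+2\sum\nolimits'\langle v_i,v_{i'}\rangle .
\]
The two brackets are non-negative. By Lemma~\ref{lem:four}(ii), it follows that
\[
 \sum_{i=1}^{M-2}|\xi_i|\,\le\,d(w_0,w_M)+4\sum\nolimits'|\langle v_i,v_{i'}\rangle|+2\delta M .
\]
We take roots, use the Cauchy--Schwarz inequality on the left, and take means. This gives
\begin{equation}\label{eq:core}
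 \sqrt{M-2}\;\EE\sqrt{|\xi_0|}\,\le\,N_{k+J}+2\sum\nolimits'\EE|\langle v_i,v_{i'}\rangle|^{1/2}+\sqrt{2\delta M}.
\end{equation}
Cut each of $v_i$ and $v_{i'}$ into $K$ vectors $u$ of the form $v(t,t+n)$. Then
\[
 |\langle v_i,v_{i'}\rangle|^{1/2}\,\le\,T+\rho(v_i,v_{i'})\sum_u\|u\| .
\]
Each $\|u\|$ has mean $N_0$, and is $\cF_{I'}$-measurable for some $I'$ with $|I'|\le3n$. Lemma~\ref{lem:orth}, with $(i'-i-1)\ell$ in place of $\ell$, gives $\EE|\langle v_i,v_{i'}\rangle|^{1/2}\le T+2K\theta N_0$. Inserting this and Lemma~\ref{lem:slow} into \eqref{eq:core}, we get
\[
 \EE\sqrt{|\xi_0|}\,\le\,C_K\bigl(M^{-1/2}+M^2\theta\bigr)N_0+CM^2 .
\]
We choose first $M$ and then $\theta$, both in terms of $K$, so that the coefficient of $N_0$ is at most $\frac18$.

Finally, let $z'(\omega)$ be the point $\mu_0$ of Lemma~\ref{lem:four}. It is determined by $z_{-\ell},z_0,z_\ell$, so $z'$ is a section of radius $\ell+n/2\le2\ell$. The construction commutes with isometries, and hence $z'_\ell=\mu_1$. By Lemma~\ref{lem:four}(i),
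\[
 \Phi(4\ell)\,\le\,4\,\EE\sqrt{d(z'_0,z'_\ell)}\,\le\,\tfrac12N_0+C .
\]
Taking the infimum over $z$ completes the proof.
\end{proof}

This fixes $\theta$, and with it the numbers $m_0$ and $Q$ of Theorem~\ref{thm:C}.

\section{The hyperbolic letter}\label{sec:drift}

So far, we only used the letters $s_1,\dots,s_m$. They cannot suffice, since rotations about a common point never give growth. In this section, we show that the letter $s_{m+1}$ forces the path of a section of radius zero to drift.

Let $o$ be the fixed point of $R$, and consider the section
\[
 c(\omega)\,:=\,B_0(y)^{-1}o .
\]
By \eqref{eq:A}, flipping $s_0(0)$ multiplies $A_t^{-1}$, for all $t>0$, on the left by a rotation about $c_0$ which is conjugate to $R^{\pm1}$. For a sequence $w\in\{0,1\}^\ZZ$, let $\EE_w$ be the mean for the law obtained from $\PP$ by replacing $s_0$ with $w$. If $w$ has period $\varpi$, this law is $S^\varpi$-invariant.

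\begin{lemma}\label{lem:drift}
For each\/ $C_*$ there is\/ $u_0=u_0(C_*,\kappa,h)$ with the following property. If\/ $w$ has period\/ $\varpi$, if\/ $u\ge1$ is an integer, and if
\[
 \EE_w\sqrt{d(c_0,c_{j\varpi})}\,\le\,C_*\qquad\text{for all}\quad0\le j\le2^u ,
\]
then\/ $u\le u_0$.
\end{lemma}

\begin{proof}
With $\phi$ from (G3), let $f_i^b=\frac1b\sum_{j=i}^{i+b-1}\phi(c_{j\varpi})$. Markov's inequality gives
\[
 \EE_w\|f_i^b\|^2\,\ge\,\varepsilon_*:=\tfrac12\exp(-4C_*^2)\qquad\text{for}\quad b\le2^u .
\]
By the parallelogram law, $\EE_w\|f_0^{2b}\|^2=\EE_w\|f_0^b\|^2-\frac14\EE_w\|f_0^b-f_b^b\|^2$. Hence some power of two $b<2^u$ satisfies $\EE_w\|f_0^b-f_b^b\|^2\le4/u$. For $f=f_0^b$ and $f'=f^b_{(K+1)b}$, we get
\[
 \EE_w\|f-f'\|^2\,\le\,4(K+1)^2/u .
\]
Apply Lemma~\ref{lem:flip} to $\alpha_{m+1}$, with $\ell=Kb\varpi$ and
\[
 I=[0,\ell+2b\varpi),\qquad I''=[b\varpi,\ell+b\varpi),\qquad I'=[\ell+b\varpi,\ell+2b\varpi).
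\]
Write $1_F$ for the indicator of $x_{m+1}\in F$. On this event, $\iota$ does not change $f$, and it replaces $f'$ by $h'f'$, where $h'$ is a random conjugate of $h^{\pm1}$. Since $\iota$ preserves the measure,
\[
 \EE_w\bigl[1_F\|f'-h'f'\|^2\bigr]\,\le\,16(K+1)^2/u .
\]
On the other hand, $\|f'\|$ is $\cF_{I'}$-measurable, so that $\EE_w[1_F\|f'\|^2]\ge p\,\varepsilon_*$.

Let $\tau>0$ be the translation length of $h$, and put $C_h=\sum_{j\in\ZZ}\ee^{-|j|\tau}$. Since $d(z,h'^jz)\ge|j|\tau$, we have $\|\frac1M\sum_{j=0}^{M-1}h'^j\phi(z)\|^2\le C_h/M$ for all $z$ and $M$. By convexity, the same holds for $f'$ in place of $\phi(z)$. Thus $\|f'\|\le\sqrt{C_h/M}+M\|f'-h'f'\|$, and therefore
\[
 p\,\varepsilon_*\,\le\,2C_h/M+32M^2(K+1)^2/u .
\]
Choosing $M\ge4C_h/(p\,\varepsilon_*)$ gives the bound on $u$.
\end{proof}

\section{The frequency of unbounded type}\label{sec:unb}

There is no conflict yet between Proposition~\ref{prop:Phi} and Lemma~\ref{lem:drift}, because the sections of large radius may be far from $c$. The letter $s_0$ ties the two together. Where this letter can be flipped, the large section must be close to $c$. Moreover, a good rational approximation of $\alpha_0$ produces many later times from which the future looks the same.

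\begin{proof}[Proof of Theorem~$\ref{thm:C}$]
Let $a/q$ be a convergent of $2\alpha_0$, let $q'>q$ be the next denominator, and put $\varepsilon=2q\alpha_0-a$. Then
\begin{equation}\label{eq:cf}
 |\varepsilon|\le\frac1{q'}\qquad\text{and}\qquad\|2t\alpha_0\|_{\TT}\ge\frac1{2q'}\quad\text{for}\quad0<|t|<q' .
\end{equation}
Since $\alpha_0$ is of unbounded type, we can take $q'/q$ as large as we like. Let $n$ be the power of $4K$ with $q'/(16K)<n\le q'/4$. We show that $nL_A>1$, provided $q'/q$ is large in terms of $\kappa,R,h$ and the bound for $\|A\|$. Assume, to the contrary, that $nL_A\le1$.

\emph{Step 1: a section which hardly moves.} The constant section $\ii$ gives $\Phi(1)^2\le2\log\|A\|_\infty$. We iterate Proposition~\ref{prop:Phi} along the powers of $4K$ below $n$. As $n$ is large, we find a section $z$ of radius $n/2$ with
\begin{equation}\label{eq:tight}
 \EE\sqrt{d(z_{-2n},z_0)}\,\le\,C .
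\end{equation}

\emph{Step 2: this section is close to the centre of a flip.} Let $\eta=1/(8q')$. By \eqref{eq:cf}, the letters $s_0(t)$ with $0<|t|\le2n$ are constant for $x_0\in(-\eta,\eta)$, while $s_0(0)$ changes at $x_0=0$. Let $n/2<t<3n/2$, and fix $y$ and the other coordinates. Then $z_{t-2n}$ is the same point for all $x_0\in(-\eta,\eta)$. The point $z_t$ takes a value $z_t^+$ for $0<x_0<\eta$ and a value $z_t^-$ for $-\eta<x_0<0$. These two differ by a rotation about $c_0$ which is conjugate to $R^{\pm1}$. By (G2),
\[
 2\,d(c_0,z_t^\pm)-C\,\le\,d(z_t^+,z_t^-)\,\le\,d(z_{t-2n},z_t^+)+d(z_{t-2n},z_t^-).
\]
Again by \eqref{eq:cf}, the arcs $(-\eta,\eta)+t\alpha_0$ are disjoint for these $t$. Stationarity and \eqref{eq:tight} give
\[
 \sum_{n/2<t<3n/2}\EE\Bigl[1_{\{|x_0|<\eta\}}\sqrt{d(z_{t-2n},z_t)}\Bigr]\,\le\,C .
\]
As $1/\eta\le128Kn$, we conclude that
\begin{equation}\label{eq:near}
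 \sum_{n/2<t<3n/2}\EE\sqrt{d(c_0,z_t^\pm)}\,\le\,Cn .
\end{equation}

\emph{Step 3: the future is periodic.} Let $0<|x_0|<\eta$, where $x_0$ has the sign of $\varepsilon$. For $0\le t\le2n$,
\[
 2(x_0+t\alpha_0)\,=\,\frac{ta}q+\Bigl(2x_0+\frac{t\varepsilon}q\Bigr).
\]
The bracket has the sign of $\varepsilon$, and its modulus is less than $\frac1{4q'}+\frac1{2q}<\frac1q$. The letter $s_0(t)$ is determined by the parity of the integer part of the left-hand side. Hence $s_0$ agrees on $[0,2n]$ with a sequence $w$ of period $2q$. Since $d(c_0,z_t)$ only involves letters in $[0,2n]$, Eq.~\eqref{eq:near} gives
\[
 \sum_{n/2<t<3n/2}\EE_w\sqrt{d(c_0,z_t)}\,\le\,Cn .
\]
Let $t'\in[0,n/2]$ be a multiple of $2q$, and let $n<t<3n/2$. By the triangle inequality and the invariance under $S^{t'}$,
\[
 \EE_w\sqrt{d(c_0,c_{t'})}\,\le\,\EE_w\sqrt{d(c_0,z_t)}+\EE_w\sqrt{d(c_0,z_{t-t'})}\,.
\]
Averaging over $t$, we get $\EE_w\sqrt{d(c_0,c_{t'})}\le C$ for all these $t'$. Now Lemma~\ref{lem:drift} bounds $n/(4q)$, and hence $q'/q$, in terms of $\kappa,R,h$. This contradicts the choice of $q'/q$. Therefore $L_A>1/n\ge4/q'$.
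\end{proof}

\section{Schr\"odinger operators on model sets}\label{sec:model}

We return to the sets $\vL_x$, and first write down their cut and project scheme.

\begin{proposition}\label{prop:model}
If\/ $1,\alpha_0,\dots,\alpha_{m+1}$ are rationally independent, then\/ $\vL_x$ is a regular model set with internal group\/ $\TT^{m+2}\times\ZZ/P\ZZ$. In particular, it is a Meyer set with pure point diffraction.
\end{proposition}

\begin{proof}
The map $n^\star=(n\alpha/P,\,n\bmod P)$ is a homomorphism from $\ZZ$ to this compact group, with dense image. Its graph is the lattice of a cut and project scheme. Let $n=Pt+r$ with $0\le r<P$, and let $i=\lfloor r/2\rfloor$. Then $t\alpha_i=n\alpha_i/P-r\alpha_i/P$. So $n\in\vL_x$ if and only if the $i$th coordinate of $n^\star$ lies in a certain half circle, which depends on $r$ and $x$. The window is thus a union of $P$ slabs, and its boundary is a null set. For the last claim, see \cite{BM,Str}.
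\end{proof}

The pairs in $\vL_x$ were chosen so that filling a pair is an elliptic jump, and moving an atom is a hyperbolic jump, at every energy.

\begin{proof}[Proof of Theorem~$\ref{thm:A}$]
We have $M(v+\lambda)=UM(v)=M(v)U'$, where
\[
 U=\begin{pmatrix}1&-\lambda\\0&1\end{pmatrix}\quad\text{and}\quad U'=\begin{pmatrix}1&0\\\lambda&1\end{pmatrix}.
\]
Put $R=U'U$ and $h=U^{-1}U'$. Their traces are $2-\lambda^2$ and $2+\lambda^2$. If the background has the values $v,v'$ on a pair, and $s\in\{0,1\}$, then
\begin{align*}
 M(v'+s\lambda)\,M(v+s\lambda)&=M(v')\,R^s\,M(v),\\
 M(v'+s\lambda)\,M(v+(1-s)\lambda)&=M(v')\,U\,h^s\,M(v).
\end{align*}
Hence the transfer matrix of one cell has the form \eqref{eq:A}. Here $Y$ is the space of backgrounds with the shift by $P$, and $L_A=P\,L(E)$.

For $0<|\lambda|<2$, the matrix $h$ is hyperbolic and $R$ is elliptic. Let $\mathcal N$ consist of $0$ and of the finitely many $\lambda$ for which $R$ has order less than $Q$. Since $R$ and $h$ do not depend on $E$ or $V_0$, Theorem~\ref{thm:C} gives a uniform lower bound for $|E|\le\|V_0\|_\infty+5$. For all other $E$ we have $|E-V(n)|\ge3$ at every site. Then some solution at least doubles at each step, and $L(E)\ge\log2$.
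\end{proof}

\begin{example}\label{ex:dioph}
If all partial quotients of $2a$ are $1$ or $2$, then $a$ has type $\frac14$. The set of such $a$ has positive Hausdorff dimension \cite{Jar}. On the other hand, given a Diophantine vector, the numbers which extend it to a non-Diophantine vector form a set of Hausdorff dimension zero, by the usual Borel--Cantelli argument. So we can choose $\alpha_1,\dots,\alpha_{m+1}$ of type $\frac14$ one after another, keeping the vector Diophantine. For almost every $\alpha_0$, the vector $\alpha$ is then $\frac14$-admissible and Diophantine. \exend
\end{example}

\section{Spectrum and transport}\label{sec:spec}

In this section, the assumptions of Theorem~\ref{thm:B} are in force. We use large transfer matrices as barriers, an idea which is well established; compare \cite{DT}. For an interval $J$, let $H_J$ be the restriction of $H$ to $J$, and write $G_J=(H_J-\zeta)^{-1}$.

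\begin{lemma}\label{lem:barrier}
There are\/ $\vartheta,N_*>0$ so that, for all\/ $E\in\RR$ and all\/ $x$, each interval of\/ $N\ge N_*$ sites contains an interval\/ $[a,b]$ with\/ $|\det(H_{[a,b]}-E)|\ge\exp(N^\vartheta)$.
\end{lemma}

\begin{proof}
By subadditivity and Theorem~\ref{thm:A}, $\EE\log\|A_n\|\ge cn$ for all $n$, with $c>0$ independent of $E$. So some word of $n$ cells has a transfer matrix of norm at least $\ee^{cn}$. Up to sign, the four entries of this matrix are determinants $\det(H_{[a,b]}-E)$ of subintervals. One of them has modulus at least $\frac12\ee^{cn}$.

As $\alpha$ is Diophantine, the phases which give this word contain a box with all sides at least $n^{-C}$, for $n\ge2$. By the Erd\H{o}s--Tur\'an--Koksma inequality \cite{KN}, every orbit segment of length $n^{C'}$ meets every such box. So the word occurs in each stretch of $n^{C'}+n$ cells, and the claim follows for any $\vartheta<1/\max\{C',1\}$.
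\end{proof}

We call such an interval $[a,b]$ a \emph{barrier} for $E$. Its characteristic polynomial has real zeros, so the same lower bound holds for each $\zeta$ with real part $E$. By Cramer's rule, $|G_{[a,b]}(a,b)|\le\exp(-N^\vartheta)$. Let $J$ be an interval with right endpoint $b$, and let $n\in J$ with $n<a$. The resolvent identity gives $G_J(n,b)=-G_J(n,a-1)\,G_{[a,b]}(a,b)$, and therefore
\begin{equation}\label{eq:green}
 |G_J(n,b)|\,\le\,\|G_J\|\exp(-N^\vartheta).
\end{equation}
The same holds for a barrier to the left of $n$.

\begin{proof}[Proof of Theorem~$\ref{thm:B}$]
Claim (i). Let $Z_N$ be the set of eigenvalues of all $H_J$ with $|J|\le2N+1$. There are at most $(2n)^{m+2}$ words of $n$ cells, so the size of $Z_N$ is polynomially bounded in $N$. Suppose that $E$ has distance more than $4\exp(-N^\vartheta)$ from $Z_N$, and let $\psi$ solve $H\psi=E\psi$. For each $n$, choose barriers $[a',b']\subset[n-N,n-1]$ and $[a,b]\subset[n+1,n+N]$, and put $J=[a',b]$. By \eqref{eq:green},
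\[
 |\psi(n)|=\bigl|G_J(n,a')\psi(a'-1)+G_J(n,b)\psi(b+1)\bigr|\le\tfrac12\max_{|n'-n|\le N+1}|\psi(n')| .
\]
By iteration, $\psi$ vanishes if it is polynomially bounded. The energies with a non-zero polynomially bounded solution are dense in the spectrum, by Schnol's theorem; see \cite{Dam}. Hence the spectrum lies within $4\exp(-N^\vartheta)$ of $Z_N$, which proves (i).

Claim (ii). We may assume that $N\ge N_*$. Let $\zeta$ lie on the boundary of the rectangle with vertices $\pm5\pm\ii/t$. Since $\|H\|\le4$, all resolvents $G_J$ have norm at most $t$. Choose a barrier $[a,b]\subset[1,N]$ for the real part of $\zeta$. The resolvent identity and \eqref{eq:green} give
\[
 \|1_{\{n>N\}}G_\ZZ\,e_0\|\,\le\,\|G_\ZZ\|\,|G_{(-\infty,b]}(0,b)|\,\le\,t^2\exp(-N^\vartheta),
\]
and likewise for $n<-N$. As $|\ee^{-\ii t\zeta}|\le\ee$ on the contour, Cauchy's formula for $\ee^{-\ii tH}$ completes the proof.
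\end{proof}

We complete the section with a consequence in higher dimensions. It is most striking for $d\ge3$, where weak random potentials are expected to conduct.

\begin{corollary}
For every\/ $d\ge1$, the Schr\"odinger operator on\/ $\ell^2(\ZZ^d)$ with the potential\/ $\lambda\sum_{j=1}^d1_{\vL_x}(n_j)$ has a spectrum of box dimension zero. For the wave packet started at the origin, each moment of the position grows at most like a power of\/ $\log t$.
\end{corollary}

\begin{proof}
The variables separate. The spectrum is the $d$-fold sum of the spectrum of $H$, and the evolution is the $d$-fold tensor power of $\ee^{-\ii tH}$. Both claims now follow from Theorem~\ref{thm:B}.
\end{proof}

\section{Concluding remarks}

The sets $\vL_x$ have the strong long-range order which is studied in \cite{BM,Str}. They are regular model sets, and their complexity is polynomial. Each sequence $s_i$ alone gives a vanishing exponent on the spectrum \cite{DL1,DL2}. Yet together, they force a positive exponent at every energy, on any background and at arbitrarily weak coupling, as independent random variables do. So neither the Meyer property nor pure point diffraction guarantees that waves can pass.

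Our method has clear limits. The number $m_0$ is very large, and we do not know whether two frequencies suffice. The numbers of a fixed type form a null set. We need this condition because Lemma~\ref{lem:loss} has to hold at every scale, and we make no claim for almost every $\alpha$. The restriction on $\lambda$ comes from the need for an elliptic jump of large order. The frequency of unbounded type is only used in Section~\ref{sec:unb}, and it may be unnecessary.

Finally, we have not proved Anderson localisation. By Theorem~\ref{thm:B}, all spectral measures are zero-dimensional. It remains open whether they are pure point for almost every $x$.

\end{document}
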